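# Local Broadcast by Gossip in Nearly Logarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the gossip model, each node of an unknown graph may call one neighbour per round. The local broadcast problem asks every node to exchange rumors with all of its neighbours. Since 2012 the best upper bound has been Haeupler's $O(\log^2 n)$ rounds, against a lower bound of $\Omega(\log n/\log\log n)$. We give a randomized algorithm that takes $O(\log n\,(\log\log n)^5)$ rounds on every graph. This determines the randomized complexity up to a power of $\log\log n$. The main tool is an entropy analogue of Yates's sampling theorem for the age of information.

## 1. Introduction

### The problem

We use the GOSSIP model of [2, 5]. The network is a simple undirected graph $G=(V,E)$ with $n$ nodes. Initially each node knows only its own identifier, its rumor, and the identifiers of its neighbours.

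In each synchronous round, every node may call at most one neighbour. The two parties to a call can exchange everything they knew at the start of the round. A node may receive any number of calls, and message size is unrestricted.

In *$k$-local broadcast*, every node must learn the rumors of all nodes within distance $k$. The case $k=1$ is called *local broadcast*. It amounts to simulating one round of the LOCAL model, in which nodes talk to all their neighbours at once.

### Previous results

- Censor-Hillel, Haeupler, Kelner and Maymounkov [2] solved local broadcast in $O(\log^3 n)$ rounds with high probability. They deduced an $O(D+\operatorname{polylog} n)$ bound for global broadcast in graphs of diameter $D$. They also observed that a nearly logarithmic number of rounds is necessary. Section 6 recalls the $\Omega(\log n/\log\log n)$ argument.
- Haeupler [5] solved local broadcast deterministically in $O(\log^2 n)$ rounds, and $k$-local broadcast in $O(k\log n+\log^2 n)$ rounds.

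To my knowledge, no $o(\log^2 n)$ bound was known for general graphs, even with randomization. Recent work [3, 4] still quotes Haeupler's bounds. The message-reduction schemes of [1] can be faster, but they let a node contact many neighbours per round.

### New results

**Theorem 1.** Fix $\gamma\ge1$. There is a randomized gossip algorithm that, on every $n$-node graph, solves local broadcast and halts within
$$O\big(\log n\,(\log\log n)^5\big)$$
rounds with probability at least $1-n^{-\gamma}$. It uses only private randomness and needs no knowledge of $n$. No node ever halts before exchanging rumors with all its neighbours.

**Corollary 2.** Suppose the nodes know a polynomial upper bound on $n$. Then, with high probability, $k$-local broadcast and the simulation of any $k$-round LOCAL algorithm take $O(k\log n\,(\log\log n)^5)$ rounds. Global broadcast takes $O(D\log n\,(\log\log n)^5)$ rounds.

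The corollary improves the previous bounds whenever $k$, respectively $D$, is $o(\log n/(\log\log n)^5)$.

### Method

Haeupler's algorithm doubles the set that an unfinished node can reach, $\log n$ times. Each doubling needs a logarithmic-length check that the two sets being joined are disjoint. We use divide and conquer instead. We build two communication schedules and join them so that their gains, measured in bits, add. Long checks are then needed only rarely.

The way to make gains add has a parallel in Yates [7, Theorem 6]. He shows that if a node samples a *stationary* age process by an *independent* renewal process, then its age is the independent sum of the two stages' ages. Stationarity means that one stage has the correct law at whatever random point the other stage selects. The result is again stationary, so the argument iterates.

We work with random routes in a graph, with conditional entropy in place of age. A route is stationary if its two ends have the same law. Lemma 5 shows that the entropies of two stationary routes nearly add when a suitable sampling step joins them, and that the result can again be made stationary. We prove this analogue from scratch.

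We borrow three ideas. Schedule reversal and edge pruning come from [2]. Our base case is Haeupler's tree gossip [5], stopped early. Repeated random trials that remove heavily represented clusters appear in [1].

Logarithms and entropies are in base 2.

## 2. Schedules

A *call map* is a function $f:V\to V$ such that $f(v)$ is either $v$ (no call) or a neighbour of $v$. Node $v$ knows $f(v)$. Wherever we leave a call map unspecified, $f(v)=v$.

A *schedule* is a word $S=f_1\cdots f_r$ of call maps. It is executed from left to right in $|S|=r$ rounds. Write $x\to_S y$ if there are nodes $x=v_0,\dots,v_r=y$ such that, for each $i$,
$$v_i=v_{i-1},\quad\text{or}\quad f_i(v_{i-1})=v_i,\quad\text{or}\quad f_i(v_i)=v_{i-1}.$$
Thus $S[x]=\{y:x\to_S y\}$ is the set of nodes that receive a message from $x$ when $S$ is executed. Let $S^*$ be the reversed word. The following facts are immediate.

- $x\to_S y$ if and only if $y\to_{S^*}x$.
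- If $x\to_S y$ and $y\to_{S'}z$, then $x\to_{SS'}z$.
- If $S$ is a subsequence of $S'$, then $S[x]\subseteq S'[x]$.

A *palindrome* is a schedule with $S=S^*$. For a palindrome, $\to_S$ is symmetric.

The algorithm maintains a set of *residual edges*, initially $E$. To *sweep* a palindrome $S$, the nodes execute it, each spreading a fresh token containing its identifier and rumor. They then delete every residual edge $xy$ with $x\to_S y$. Both endpoints know of the deletion, and they have exchanged rumors. Edges are deleted only in sweeps. Deleted edges remain available for calls.

A node is *active* if it has a residual edge. Local broadcast is complete once no node is active. Inactive nodes continue to play their part in any schedule that is replayed.

**Lemma 3 (Haeupler's tree gossip).** In $t(t+1)$ rounds the nodes can build a schedule $F$ of length $t$ such that $|F[v]|\ge2^t$ for every node $v$ that is still active. All calls use edges that were residual at the start.

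*Proof.* Let $T_0$ be the empty schedule. In step $i=1,\dots,t$, each active node $v$ chooses a residual neighbour $f_i(v)$. Put $T_i=f_iT_{i-1}$ and sweep $T_iT_i^*$, which takes $2i$ rounds.

We show by induction that $|T_i[v]|\ge 2^i$ if $v$ is active after step $i$. Let $w=f_i(v)$. The edge $vw$ was residual after step $i-1$, so both endpoints were active then. The sets $T_{i-1}[v]$ and $T_{i-1}[w]$ are disjoint. This is trivial for $i=1$, and for $i>1$ an intersection would have made the previous sweep delete $vw$. Both sets lie in $T_i[v]$, which completes the induction. Take $F=T_t$. ∎

## 3. Stationary routes and the sampling lemma

Everything in this section is deterministic once the schedules are fixed. The random variables are used only in the analysis.

For a schedule $S$ and a probability distribution $\pi$ on $V$, define the *stationary gain* and the *expansion* by
$$g_S(\pi)=\max\{H(Y\mid X):\ X\sim\pi,\ Y\sim\pi,\ X\to_S Y\},$$
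$$u_S(\pi)=\max\{H(W)-H(\pi):\ X\sim\pi,\ X\to_S W\}.$$
The maxima are over joint laws for which the relation holds almost surely. They exist by compactness. Both quantities are nonnegative, since a route may stay put. Neither decreases when $S$ is replaced by a schedule containing it as a subsequence. Equal marginals give $H(Y\mid X)=H(X\mid Y)$, so
$$g_{S^*}(\pi)=g_S(\pi).\tag{1}$$

*Interpretation (not used below).* Let each node $y$ generate updates at Poisson rate $\pi(y)$. The freshest update generated in $S[x]$ has mean age $1/\pi(S[x])$, compared with $1/\pi(x)$ for $x$ alone. Any pair in the definition of $g_S$ satisfies $I(X;Y)\ge\mathbb E\log(1/\pi(S[X]))$. So $g_S(\pi)$ is a lower bound on the average reduction in the logarithm of the mean age.

**Lemma 4.**

(a) If $|F[v]|\ge2^\tau$ for every $v$ in the support of $\pi$, then $g_{FF^*}(\pi)+u_F(\pi)\ge\tau$.

(b) If $X\sim\pi$, $W\sim\sigma$ and $X\to_F W$ almost surely, then for every schedule $S$,
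$$g_{FSF^*}(\pi)\ge g_S(\sigma)-\big(H(\sigma)-H(\pi)\big).$$

(c) If $\pi=p\pi_1+(1-p)\pi_2$ with $0\le p\le 1$, then
$$g_S(\pi)\ge p\,g_S(\pi_1)+(1-p)\,g_S(\pi_2),$$
$$u_S(\pi)\ge p\,u_S(\pi_1)+(1-p)\,u_S(\pi_2)-1.$$

*Proof.* (a) Let $X\sim\pi$ and let $W$ be uniform on $F[X]$. Given $W$, let $Y$ be a conditionally independent copy of $X$. Then $Y\sim\pi$ and $X\to_{FF^*}Y$. By data processing,
$$H(\pi)-H(Y\mid X)=I(X;Y)\le I(X;W)\le H(\pi)+u_F(\pi)-\tau.$$

(b) Form a Markov chain $X,W,W',Y$ in which $(W,W')$ attains $g_S(\sigma)$ and $(Y,W')$ has the law of $(X,W)$. This is possible because $W'\sim\sigma$. Then $Y\sim\pi$ and $X\to_{FSF^*}Y$. By data processing,
$$H(\pi)-H(Y\mid X)\le I(W;W')=H(\sigma)-g_S(\sigma).$$

(c) Mix the optimal joint laws with weights $p$ and $1-p$. Conditioning on the mixture component cannot increase $H(Y\mid X)$ or $H(W)$. For the second inequality, also use $H(\pi)\le pH(\pi_1)+(1-p)H(\pi_2)+1$. ∎

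Concatenating two schedules need not add their gains, because both may explore the same set. The following sampling step prevents this.

**Definition.** Let $\Lambda$ and $M$ be palindromes and let $U\subseteq V$. A map $\rho:U\to V$ is a *$b$-bridge for $\Lambda$ carried by $M$* if:

- **(B0)** $y\to_M\rho(y)$ for every $y\in U$.
- **(B1)** Every node has at most $2^b$ preimages under $\rho$.
- **(B2)** For all $x,z\in V$, at most $2^b$ nodes $y\in U\cap\Lambda[x]$ satisfy $\rho(y)\in\Lambda[z]$.

**Lemma 5 (sampling lemma).** Let $\rho$ be such a bridge, let $\pi$ be supported on $U$, and let $\pi'$ be the image of $\pi$ under $\rho$. Then $H(\pi')\ge H(\pi)-b$. Moreover, if $S_1$ and $S_2$ are each subsequences of $\Lambda$, then
$$g_{S_1MS_2M}(\pi)\ \ge\ g_{S_1}(\pi)+g_{S_2}(\pi')-b.$$

*Proof.* The first claim follows from (B1).

Let $(X,Y)$ attain $g_{S_1}(\pi)$. By stationarity $Y\sim\pi$, so $\rho(Y)\sim\pi'$. We can therefore draw $Z$, conditionally independent of $(X,Y)$ given $\rho(Y)$, so that $(\rho(Y),Z)$ attains $g_{S_2}(\pi')$. The chain rule gives
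$$H(Y,Z\mid X)=g_{S_1}(\pi)+g_{S_2}(\pi').$$
We have $Y\in\Lambda[X]$. Since $\Lambda$ is a palindrome, we also have $\rho(Y)\in\Lambda[Z]$. Thus (B2) gives $H(Y\mid X,Z)\le b$, and so
$$H(Z\mid X)\ge g_{S_1}(\pi)+g_{S_2}(\pi')-b.$$

Finally, draw $X'$ from $\pi$ conditioned on $\rho(X')=Z$. Since $Z\sim\pi'$, we have $X'\sim\pi$. Also
$$X\to_{S_1}Y\to_M\rho(Y)\to_{S_2}Z\to_M X'.$$
As $Z$ is a function of $X'$, we have $H(X'\mid X)\ge H(Z\mid X)$. ∎

## 4. Building a bridge

### Parameters

Until Section 6, assume that the nodes know a number $N\ge n$. Put
$$\ell=\lceil\log\log N\rceil,\qquad t=10\ell^2,\qquad K=6t,\qquad \lambda=\lceil8(\gamma+3)\ln N\rceil.$$
We take $N\ge N_0$, where $N_0=N_0(\gamma)$ is a sufficiently large constant. In particular,
$$\ell\ge2,\qquad t\le8\ell\log N,\qquad 12K\lambda\le2^{2\ell},\qquad 24\lambda^2\le2^t.\tag{2}$$

Let $\xi$ be a sum of independent Bernoulli variables with mean $\mu$. The Chernoff bounds [6, Chapter 4] state that $\Pr(\xi\le\mu/2)\le e^{-\mu/8}$, and that $\Pr(\xi\ge R)\le2^{-R}$ for $R\ge6\mu$. Hence each of the following conclusions fails with probability at most $N^{-\gamma-3}$.

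- **(C1)** If $\mu\ge\lambda$, then $\xi\ge\mu/2$.
- **(C2)** If $\nu\ge\max(\mu,\lambda)$, then $\xi\le6\nu$.

**Lemma 6.** Let $\Lambda$ be a palindrome and $\beta\ge1$ an integer, and let $A$ be the current set of active nodes. There is a procedure $\mathrm{Bridge}(\Lambda,\beta)$ that takes $3K(4|\Lambda|+5)$ rounds and builds a palindrome $M$ of length $2(K+3)$. The calls of $M$ use only edges that were residual when the procedure started.

With probability $1-O(KN^{-\gamma-1})$, there are disjoint sets $U,U'\subseteq A$ such that:

1. Every node still active at the end belongs to $U\cup U'$.
2. There is a $(\beta+2\ell)$-bridge $\rho:U\to A$ for $\Lambda$ carried by $M$.
3. Every $y\in U'$ has $|M[y]|\ge2^{2t\beta}$.

### The procedure

Put $s=2^{3t\beta}$ and $m=s^2=2^{K\beta}$. Each $y\in A$ chooses a list $L_0(y)$ of $m$ residual neighbours, or all of them if it has fewer. All nodes of $A$ start *open*. Every random choice below uses fresh private randomness.

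**Trials.** For $i=1,\dots,K$:

1. Each open $y$ chooses $a_i(y)$ and $p_i(y)$ independently and uniformly from $L_{i-1}(y)$.
2. The nodes sweep the palindrome
$$Q_i=(a_i\Lambda\Lambda a_i)\,p_i\,(a_i\Lambda\Lambda a_i).$$
3. Each open $y$ lets $L_i(y)$ consist of the members of $L_{i-1}(y)$ that are still residual neighbours.
   - If $L_i(y)$ is empty, $y$ becomes *exhausted*.
   - If $|L_i(y)|\ge2^{-\beta}|L_{i-1}(y)|$, then $y$ becomes *locked* and chooses $f(y)$ uniformly from $L_i(y)$.
   - Otherwise $y$ stays open.

A node still open after trial $K$ would have $1\le|L_K(y)|<m2^{-K\beta}=1$. So every node of $A$ ends up locked or exhausted.

**Hubs.** Call an exhausted node $y$ *rich* if $|L_0(y)|=m$. Every edge from a rich node to its original list was deleted by one of the sweeps. Hence $Q=Q_1\cdots Q_K$ carries messages in both directions between $y$ and each member of $L_0(y)$.

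4. Execute $Q$, so that each node $z$ learns the set $P(z)=\{y\text{ rich}:z\in L_0(y)\}$.
5. Each $z$ with $P(z)\neq\emptyset$ chooses $r(z)$ uniformly from $P(z)$. Call $z$ *popular* if $|P(z)|\ge s$. Each popular node becomes a *hub* with probability $2\lambda/m$.
6. Execute $Q$ again, so that each rich $y$ learns the hubs in $L_0(y)$. If there are any, it chooses $q(y)$ uniformly among them.

Return $M=M_0M_0^*$, where $M_0=f\,a_1\cdots a_K\,r\,q$.

### Proof of Lemma 6

The running time, the length of $M$ and the claim about its edges are clear from the description.

Let $U$ be the set of locked nodes and $U'$ the set of rich nodes. An exhausted node that is not rich listed all of its residual edges and lost them all. This proves item 1.

We apply (C1) and (C2) a total of $O(Kn^2)$ times, each time conditionally on the earlier choices. A union bound then gives the stated probability, so we assume that all these conclusions hold.

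Let $O_i$ be the set of nodes open at the start of trial $i$, and let $U_i$ be the set locked in that trial. Put $B=6\cdot2^\beta\lambda$. Condition on everything up to the end of sweep $i$. For $y\in U_i$ and any set $Z$ determined by that time, the locking rule gives
$$\Pr(f(y)\in Z)\le2^\beta\,\frac{|L_{i-1}(y)\cap Z|}{|L_{i-1}(y)|}.\tag{3}$$
These choices are conditionally independent for different $y$.

**Few sampled edges join any two regions.** Define
$$Z_i(z)=\Lambda[z]\cup\{a_i(w):w\in\Lambda[z]\}.$$
We claim that, for all $i,x,z$,
$$\big|\{y\in U_i\cap\Lambda[x]:f(y)\in Z_i(z)\}\big|\le B.\tag{4}$$
Condition on the earlier trials and on $a_i$, and set
$$\mu=\sum_{y\in O_i\cap\Lambda[x]}\frac{|L_{i-1}(y)\cap Z_i(z)|}{|L_{i-1}(y)|}.$$

If $\mu<\lambda$, then (3) bounds the conditional mean of the count in (4) by $2^\beta\lambda$. So (C2) gives (4).

If $\mu\ge\lambda$, then (C1) gives a node $y_0\in O_i\cap\Lambda[x]$ with $p_i(y_0)\in Z_i(z)$. The schedule $a_i\Lambda\Lambda a_i$ connects any two nodes of $\Lambda[x]$, through $x$. It also connects any two nodes of $Z_i(z)$, through $z$. Using the call of $y_0$ in the middle, $Q_i$ therefore connects every node of $\Lambda[x]$ to every node of $Z_i(z)$. The sweep deletes all residual edges between these sets, so the count in (4) is zero.

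**Each target has enough representatives.** For $h\in A$, put
$$C_i(h)=\{h\}\cup\{y\in O_i:a_i(y)=h\}\subseteq A.$$
We claim that
$$\big|\{y\in U_i:f(y)=h\}\big|\le B\,|C_i(h)|.\tag{5}$$
Let $\nu$ be the expected number of $y\in O_i$ with $a_i(y)=h$, given the earlier trials. If $\nu\ge\lambda$, then (C1) gives $|C_i(h)|\ge\nu/2$. So $\nu\le\lambda|C_i(h)|$ in all cases. By (3), the count in (5) has conditional mean at most $2^\beta\nu\le2^\beta\lambda|C_i(h)|$. Now (C2) gives (5).

**Item 2.** The map $\rho$ is needed only for the analysis. For each $i$ and $h$, map the set $\{y\in U_i:f(y)=h\}$ into $C_i(h)$, using each element at most $B$ times. This is possible by (5), and it defines $\rho:U\to A$.

- For $y\in U_i$ we have $y\to_{fa_i}\rho(y)$, and $fa_i$ is a subsequence of $M$. This gives (B0).
- For each $i$, a node $w$ can lie in $C_i(h)$ only if $h\in\{w,a_i(w)\}$. So $w$ has at most $2KB$ preimages.
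- If $y\in U_i$, then $f(y)\in\{\rho(y),a_i(\rho(y))\}$. Thus $\rho(y)\in\Lambda[z]$ implies $f(y)\in Z_i(z)$. By (4), the count in (B2) is at most $KB$.

By (2), $2KB\le2^{\beta+2\ell}$, so (B1) and (B2) hold.

**Item 3.** By (2), $s\ge24\lambda^2\,2^{2t\beta}$.

The original list of a rich node contains at most $2\lambda$ hubs in expectation. By (C2) it contains at most $12\lambda$. Condition on the hubs. A hub $z$ is then chosen independently by each of the at least $s$ members of $P(z)$, with probability at least $1/(12\lambda)$. Since $s/(12\lambda)\ge\lambda$, (C1) shows that every hub is chosen by at least $s/(24\lambda)\ge2^{2t\beta}$ nodes.

Now fix a rich node $y$. Suppose first that at least half of $L_0(y)$ is popular. The expected number of hubs in $L_0(y)$ is then at least $\lambda$, so by (C1) there is one. The subsequence $qq$ of $M$ connects $y$ to every node that chose the same hub as $y$. There are at least $2^{2t\beta}$ of these.

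Otherwise, at least $m/2$ nodes $z\in L_0(y)$ each choose $r(z)=y$ with probability at least $1/s$. The expected number that do so is at least $s/2\ge\lambda$. By (C1), at least $s/4\ge2^{2t\beta}$ do so, and all of them lie in $M[y]$. ∎

## 5. The algorithm

Procedure $\mathcal P_j$ acts on the current residual graph and returns two schedules $(F,\Gamma)$.

**Procedure $\mathcal P_0$.** Run Lemma 3 with parameter $t$ to obtain $F$. Return $(F,FF^*)$.

**Procedure $\mathcal P_{j+1}$.**

1. Run $\mathcal P_j$, obtaining $(F_1,\Gamma_1)$.
2. Run $\mathcal P_j$ again on the remaining residual graph, obtaining $(F_2,\Gamma_2)$.
3. Put $\Theta=F_2\Gamma_1F_2^*$ and $\Lambda=\Gamma_2\Theta\Theta^*\Gamma_2^*$.
4. Run $\mathrm{Bridge}(\Lambda,2^j)$, obtaining $M$.
5. Return $F=MF_2F_1$ and $\Gamma=M\Gamma_2M\Theta M$.

Forming a schedule requires no communication, since each node only rearranges its own entries. All lengths and running times depend only on $j$ and $N$, so the nodes stay synchronized.

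By induction, every call made by a run of $\mathcal P_j$, or appearing in its output, uses an edge that was residual when the run began. In particular:

$(\star)$ If $v$ was active when the run began, then so was every node of $F[v]$.

Define
$$b_j=2^j+2\ell,\qquad \tau_0=t,\qquad \tau_{j+1}=2\tau_j-(j+3)b_j.$$
Note that $\tau_j\le t2^j$.

**Proposition 7.** Suppose the conclusions of Lemma 6 hold for every call of Bridge within a run of $\mathcal P_j$, and the run returns $(F,\Gamma)$. Then every distribution $\pi$ supported on the nodes active at the end of the run satisfies
$$g_\Gamma(\pi)+(j+1)\,u_F(\pi)\ge\tau_j.$$

The assertion holds for all $\pi$ simultaneously, so $\pi$ may depend on the algorithm's random choices.

*Proof.* For $j=0$, combine Lemmas 3 and 4(a).

Assume the result for $j$ and consider a run of $\mathcal P_{j+1}$. Write $c=j+1$, $\tau=\tau_j$ and $b=b_j$. Let $A_1\supseteq A_2$ be the active sets after steps 1 and 2.

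**Step 1: putting both halves on the same distribution.** We show that every $\sigma$ supported on $A_2$ satisfies
$$g_{\Gamma_2}(\sigma)+g_\Theta(\sigma)+(c+1)\,u_{F_2F_1}(\sigma)\ge2\tau.\tag{6}$$
Let $(X,W)$ attain $u_2:=u_{F_2}(\sigma)$, and let $\tilde\sigma$ be the law of $W$. By $(\star)$, $\tilde\sigma$ is supported on $A_1$. Put $u_1=u_{F_1}(\tilde\sigma)$. The induction hypothesis for the two runs gives
$$g_{\Gamma_2}(\sigma)\ge\tau-cu_2,\qquad g_{\Gamma_1}(\tilde\sigma)\ge\tau-cu_1.$$
By Lemma 4(b),
$$g_\Theta(\sigma)\ge\tau-cu_1-u_2.$$
Composing the pairs that attain $u_2$ and $u_1$ gives $u_{F_2F_1}(\sigma)\ge u_1+u_2$. Since $u_1\ge0$, inequality (6) follows.

**Step 2: locked nodes.** Let $U$, $U'$ and $\rho:U\to A_2$ be given by Lemma 6. Suppose that $\pi$ is supported on $U$, and let $\pi'$ be its image under $\rho$. Both distributions are supported on $A_2$.

Apply Lemma 5 with $(S_1,S_2)=(\Gamma_2,\Theta)$. Since $\Gamma_2M\Theta M$ is a subsequence of $\Gamma$,
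$$g_\Gamma(\pi)\ge g_{\Gamma_2}(\pi)+g_\Theta(\pi')-b.\tag{7}$$
Apply it again with $(S_1,S_2)=(\Theta^*,\Gamma_2^*)$. The reverse of $\Theta^*M\Gamma_2^*M$ is $M\Gamma_2M\Theta$, which is also a subsequence of $\Gamma$. By (1),
$$g_\Gamma(\pi)\ge g_\Theta(\pi)+g_{\Gamma_2}(\pi')-b.\tag{8}$$

Next,
$$u_F(\pi)\ge u_{F_2F_1}(\pi),\qquad u_F(\pi)\ge u_{F_2F_1}(\pi')-b.\tag{9}$$
The first inequality is monotonicity. For the second, move from $X\sim\pi$ to $\rho(X)$ along $M$, continue with a pair attaining $u_{F_2F_1}(\pi')$, and use $H(\pi')\ge H(\pi)-b$.

Average (7) and (8), average the two inequalities in (9), and apply (6) to both $\pi$ and $\pi'$. This gives
$$g_\Gamma(\pi)+(c+1)\,u_F(\pi)\ge2\tau-b-\tfrac12(c+1)b.\tag{10}$$

**Step 3: rich nodes.** Suppose that $\pi$ is supported on $U'$. The schedule $\Gamma$ contains $MM^*=MM$ as a subsequence, and $F$ contains $M$. By Lemma 4(a) and item 3 of Lemma 6,
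$$g_\Gamma(\pi)+u_F(\pi)\ge t2^{j+1}\ge2\tau.$$
So (10) holds in this case too.

**Step 4: mixtures.** Any distribution on the final active set is a mixture of a distribution on $U$ and one on $U'$. By Lemma 4(c), it satisfies (10) with a further loss of at most $c+1$. Since $b\ge2$, the total loss is at most
$$b+\tfrac12(c+1)b+(c+1)\le(c+2)b=(j+3)b_j.$$
This proves the assertion for $j+1$. ∎

Let $J$ be the least nonnegative integer with $t2^J\ge8\ell\log N$. By (2), $t2^J\le16\ell\log N$. Also $J\le\ell$, because $2^\ell\ge\log N$ and $t\ge8\ell$.

**Proposition 8.** Procedure $\mathcal P_J$ takes $O(\ell^5\log N)$ rounds. If $n\le N$, then with probability at least $1-N^{-\gamma}$ it leaves no active node.

*Proof.* **Correctness.** There are fewer than $2^J\le2\log N$ calls of Bridge. Lemma 6 applies to each, conditionally on the past. The probability that any fails is $O(KN^{-\gamma-1}\log N)$, which is at most $N^{-\gamma}$ for $N\ge N_0$. Suppose none fails.

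Unrolling the recurrence for $\tau_j$ gives
$$\frac{\tau_J}{2^J}=t-\sum_{j<J}\frac{(j+3)(2^j+2\ell)}{2^{j+1}}\ge t-(\ell+2)\Big(\frac\ell2+2\ell\Big)\ge t-5\ell^2=\frac t2.$$
Hence $\tau_J\ge4\ell\log N$.

Suppose some node is still active, and let $\pi$ be the point mass at that node. Then $g_\Gamma(\pi)=0$ and $u_F(\pi)\le\log n$. Proposition 7 gives
$$4\ell\log N\le\tau_J\le(J+1)\log n\le(\ell+1)\log N,$$
a contradiction.

**Running time.** Let $\varphi_j$ and $\psi_j$ be the lengths of the schedules $F$ and $\Gamma$ returned by $\mathcal P_j$. We have $\varphi_0=t$ and $\psi_0=2t$. Since $|M|=O(t)$,
$$\varphi_{j+1}=2\varphi_j+O(t),\qquad \psi_{j+1}=2\psi_j+2\varphi_j+O(t).$$
Therefore $\varphi_j=O(t2^j)$ and $\psi_j=O((j+1)t2^j)$.

In $\mathcal P_{j+1}$ we have $|\Lambda|=4(\varphi_j+\psi_j)$. By Lemmas 3 and 6, the running times $R_j$ satisfy
$$R_0=t(t+1),\qquad R_{j+1}=2R_j+O\big((j+1)t^22^j\big).$$
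It follows that
$$R_J=O\big((J+1)^2\cdot t\cdot t2^J\big)=O(\ell^2\cdot\ell^2\cdot\ell\log N).\qquad∎$$

## 6. The main results and the remaining gap

**Proof of Theorem 1.** Run the algorithm of Proposition 8 successively with $N=N_0,N_0^2,N_0^4,\dots$, each time on the current residual graph. The procedures are well defined, with the stated running times, even when $N<n$.

A node halts at the end of the first such run after which it is inactive. By then it has exchanged rumors with all its neighbours. Later runs never involve it, since they use only edges that are residual when they begin.

The first guess with $N\ge n$ satisfies $N\le\max(N_0,n^2)$. With probability at least $1-n^{-\gamma}$, all nodes halt by the end of that run. Since $\log N$ doubles from each run to the next, the total time is $O(\log n\,(\log\log n)^5)$. ∎

**Proof of Corollary 2.** Run $\mathcal P_J$ once with the known bound, and let each node record its calls. If the run succeeds, the record is a schedule $S$ with $x\to_S y$ for all adjacent $x$ and $y$. Each replay of $S$ simulates one LOCAL round. So $k$ executions solve $k$-local broadcast, and $D$ executions solve global broadcast. ∎

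**The known lower bound.** For completeness, we recall why $\Omega(\log n/\log\log n)$ rounds are necessary (cf. [2]). Let $T\ge1$ and $d=4T+4$, and suppose that $d^{T+1}\le n/2$. This allows $T=\Theta(\log n/\log\log n)$.

Take an edge-maximal $n$-node graph with maximum degree at most $d$ and no cycle of length at most $T+1$. By maximality, any two nodes of degree less than $d$ are within distance $T$. So there are at most $d^{T+1}\le n/2$ such nodes, and the graph has at least $nd/4>nT$ edges.

In any $T$-round execution, some edge therefore carries no call. Every other path between its endpoints has length more than $T$, so they cannot have exchanged rumors.

**What remains open.** The randomized complexity of local broadcast lies between $\Omega(\log n/\log\log n)$ and $O(\log n\,(\log\log n)^5)$. We do not determine the exact power of $\log\log n$. We also do not improve the deterministic $O(\log^2 n)$ bound, or the bounds for $k$-local broadcast with $k\ge\log n$. Randomness enters only through Lemma 6, so a deterministic version of that lemma would make Theorem 1 deterministic.

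## References

[1] S. Bitton, Y. Emek, T. Izumi and S. Kutten. Message reduction in the LOCAL model is a free lunch. DISC 2019. arXiv:1909.08369.

[2] K. Censor-Hillel, B. Haeupler, J. A. Kelner and P. Maymounkov. Global computation in a poorly connected world: fast rumor spreading with no dependence on conductance. STOC 2012. arXiv:1104.2944.

[3] F. Dufoulon, W. K. Moses Jr. and G. Pandurangan. Fast gossip-based rumor spreading using small messages. PODC 2026. arXiv:2605.14376.

[4] F. Dufoulon, G. Pandurangan, P. Robinson and M. Scquizzato. The singular optimality of distributed computation in LOCAL. 2024. arXiv:2411.07011.

[5] B. Haeupler. Simple, fast and deterministic gossip and rumor spreading. SODA 2013; *Journal of the ACM*, 2015. arXiv:1210.1193.

[6] M. Mitzenmacher and E. Upfal. *Probability and Computing*. Cambridge University Press, 2005.

[7] R. D. Yates. The age of information in networks: moments, distributions, and sampling. *IEEE Transactions on Information Theory*, 2020. arXiv:1806.03487.
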